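\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,enumerate,hyperref}
\let\pa\partial
\let\eps\varepsilon
\newcommand{\R}{\mathbb R}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\diver}{\operatorname{div}}
\newcommand{\sym}{\operatorname{sym}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\V}{\mathcal V}
\newcommand{\W}{\mathcal W}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cF}{\mathcal F}
\newcommand{\cR}{\mathcal R}
\newcommand{\cA}{\mathcal A}
\newcommand{\ha}{\mathsf h}
\newcommand{\va}{\mathsf v}
\newcommand{\ea}{\mathsf e}
\newcommand{\Za}{\mathsf Z}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]

\begin{document}

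\title[Pinch-off of a viscous jet]{Finite-time pinch-off of a viscous jet for the free-boundary Navier--Stokes equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a smooth solution of the three-dimensional incompressible Navier--Stokes equations, with a free surface, surface tension and no external force, in which a liquid jet breaks at a single point in finite time. The radius of the neck vanishes linearly in time, and the singularity has the self-similar form predicted by Eggers in 1993. We first prove, without computer assistance, that the one-dimensional slender jet model has an analytic self-similar solution. An approximate three-dimensional flow is built from it. Estimates that are uniform in the local aspect ratio of the jet then allow us to correct this flow to an exact solution up to the singular time.
\end{abstract}
\maketitle

\section{Introduction}
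A liquid jet decays into drops because surface tension amplifies long-wave perturbations of a cylinder \cite{Ray}. This process governs dripping taps, sprays, ink-jet printing and fibre spinning \cite{EgVi}. Every drop is formed by a \emph{pinch-off}, in which the radius of a neck reaches zero in finite time.

The underlying model is the Navier--Stokes system with a free surface. Since the neck is slender, it is usually replaced by the one-dimensional model of Eggers and Dupont \cite{EgDu}. Eggers \cite{Eg93,Eg95} found numerically a self-similar solution of this model in which inertia, viscosity and surface tension balance. At time $|t|$ before breakup its minimal radius is $0.0304\,\gamma|t|/\mu$, where $\gamma$ is the surface tension and $\mu$ the viscosity, and its length is proportional to $|t|^{1/2}$. He argued formally that it describes a singularity of the full equations. The prediction has been compared with experiments \cite{Kow,EgVi}, and Brenner, Lister and Stone \cite{BLS} computed a sequence of further profiles with thinner necks. Papageorgiou \cite{Pap} found the corresponding solution without inertia.

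Much less has been proved. Local solvability of the free surface problem, and global solvability near stable equilibria, are classical \cite{Bea,Sol}. Splash singularities, in which two parts of a regular surface meet from outside, were constructed in \cite{CCFGG,CoSh}; see also \cite{GiGu} for a collapsing bubble with surface tension. In these solutions the liquid does not break. Renardy \cite{Ren} proved breakup for the one-dimensional model without inertia. For inviscid jets, well-posedness and the dynamics near the cylinder are studied in \cite{Yan,ShYa}. Related recent results concern corner formation for capillary water waves \cite{CCGGP} and pinch-off under surface diffusion \cite{Whe}.

We know of no proof of pinch-off for the Navier--Stokes equations, and of no existence proof for a profile of Eggers type. This paper gives both. The method develops an idea that Bukal and Muha \cite{BuMu} used for a fluid layer beneath an elastic plate. They track the thickness in the Korn, Poincar\'e and trace inequalities, obtain bounds without an ansatz for the unknowns, and then compare the solution with an approximation rebuilt from the reduced model. We apply this scheme \emph{at every scale near the singular point}, where the aspect ratio tends to zero by itself. Other borrowed ideas are as follows. Expansion at the stagnation point and shooting in two parameters is the numerical procedure of \cite{Eg93,BLS}. Gaining damping from many derivatives, and tolerating finitely many unstable modes, is a strategy used for instance by Merle, Rapha\"el, Rodnianski and Szeftel \cite{MRRS}.

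\subsection{Problem formulation}
The liquid occupies $\Omega(t)=\{(x',z)\in\R^2\times\R:\ |x'|<R(t,z)\}$, which has outer normal $n$. The density $\varrho$ and the coefficients $\mu,\gamma$ are positive constants. The velocity $u$, the pressure $p$ and the radius $R$ satisfy
\begin{equation}\label{NS}
\begin{aligned}
\varrho(u_t+u\cdot\nabla u)&=\diver(2\mu\sym\nabla u-pI),&\quad \diver u&=0&&\text{in }\Omega(t),\\
(2\mu\sym\nabla u-pI)n&=-\gamma(\diver_{\pa\Omega}n)\,n,& R_t+u_3R_z&=u_r&&\text{on }\pa\Omega(t).
\end{aligned}
\end{equation}

\noindent{\em Boundary conditions and symmetry.} All unknowns are $L$-periodic in $z$ and axisymmetric without swirl. We denote by $v(t,z)$ the mean of $u_3$ over a cross-section. The singular time will be $t=0$.

\smallskip
\noindent{\em Scaling and the reduced model.} By a change of the units of mass, length and time, any triple $(\varrho,\mu,\gamma)$ can be turned into any other. We may therefore take
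\begin{equation}\label{units}
\varrho=1,\qquad \mu=\tfrac16,\qquad \gamma=k\eps,\qquad\text{and write }R=\eps h,
\end{equation}
with $k,\eps>0$ at our disposal. In the mass coordinate $m$, defined by $z_m=h^{-2}$ and $z_t=v$, the Eggers--Dupont model is
\begin{equation}\label{ED}
h_t=-\tfrac12h^3v_m,\qquad v_t=\big(kh+\tfrac12h^4v_m\big)_m .
\end{equation}

\subsection{Main results}
The first result concerns the reduced model. We write $\jb\xi=(1+\xi^2)^{1/2}$, and $a\asymp b$ means $C^{-1}b\le a\le Cb$.

\begin{theorem}\label{tm:profile}
There are $k\in(3,\frac{11}2)$ and real-analytic functions $H,V$ on $\R$, with $H(0)=1$, such that
\begin{equation}\label{ss}
h^*=|t|H(\xi),\qquad v^*=|t|^{-1/2}V(\xi),\qquad \xi=m|t|^{-5/2},
\end{equation}
solves \eqref{ED} for $t<0$, and for all $j\ge0$
\begin{equation}\label{symb}
H\asymp\jb\xi^{2/5},\qquad |H^{(j)}|\le C_j\jb\xi^{2/5-j},\qquad |V^{(j)}|\le C_j\jb\xi^{-1/5-j}.
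\end{equation}
\end{theorem}

The map $\zeta(\xi)=\sqrt6\,\big(\int_0^\xi H^{-2}-2V(0)\big)$ is a diffeomorphism of $\R$. The Eulerian profiles are defined by $\phi(\zeta(\xi))=H(\xi)/(6k)$ and $\psi(\zeta(\xi))=\sqrt6\,V(\xi)$. The second and principal result is that they occur in a true Navier--Stokes flow.

\begin{theorem}\label{tm:main}
Let $\varrho,\mu,\gamma>0$ and $\nu=\mu/\varrho$. There are $L,T_0,\kappa>0$ and a solution $(u,p,R)$ of \eqref{NS} for $-T_0\le t<0$, of class $C^\infty$ up to the boundary, such that
\[
R(t,z)\asymp|t|+z^2\qquad\text{for }|z|\le L/2 .
\]
In particular, at $t=0$ the jet pinches off at exactly one point per period. Moreover, as $t\uparrow0$, locally uniformly in $\zeta\in\R$,
\begin{align*}
R\big(t,\zeta\sqrt{\nu|t|}\big)&=\frac\gamma\mu|t|\,\big(\phi(\zeta)+O(|t|^\kappa)\big),\\
v\big(t,\zeta\sqrt{\nu|t|}\big)&=\sqrt{\nu/|t|}\,\big(\psi(\zeta)+O(|t|^\kappa)\big).
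\end{align*}
\end{theorem}

\begin{remark}
At the stagnation point $\xi=0$ we have $\phi=1/(6k)\in(\frac1{33},\frac1{18})$. This interval contains Eggers's numerical value $0.0304\ldots$. We do not prove that the profile in this range is unique. Nor do we prove that the singularity is stable: the construction adjusts finitely many parameters.
\end{remark}

Section \ref{sec:energy} contains the estimates on thin cylinders. Theorem \ref{tm:profile} is proved in Section \ref{sec:profile} and Theorem \ref{tm:main} in Section \ref{sec:EE}. The linearization of the reduced model is treated in Appendix \ref{app}.

\section{Energy estimates on thin domains}\label{sec:energy}

\subsection{Notation and definitions}
We work on the cylinder $B\times\R\ni(y,m)$, or on its periodic version, where $B$ is the unit disc. The measure $\dd y$ is normalized so that $|B|=1$, and $\overline f=\int_Bf\dd y$. Scalars are radial in $y$. Vector fields have the form $\varphi=(\varphi',\varphi_3)$ with $\varphi'=\varphi_r\,y/|y|$ and $\varphi_r,\varphi_3$ radial. For a thickness $0<\delta\le1$ put $\nabla_\delta=(\delta^{-1}\nabla_y,\pa_m)$, with corresponding $\diver_\delta$ and $\Delta_\delta$, and
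\begin{align*}
\Gamma_r\varphi&=\delta^{-1}\varphi_r|_{\pa B}=\tfrac12\,\overline{\delta^{-1}\diver_y\varphi'},\\
\Gamma_3\varphi&=\delta^{-1}(\varphi_3|_{\pa B}-\overline{\varphi_3})=\tfrac12\,\overline{\delta^{-1}y\cdot\nabla_y\varphi_3}.
\end{align*}
Given $u(t,y,m)$, $p(t,y,m)$ and $h(t,m)>0$, set
\begin{gather*}
v=\overline{u_3},\qquad q=\delta h^2h_m,\qquad w=u-(\delta h_ty,v),\\
M=\diag(h^{-1},h^{-1},h^2)-qh^{-1}(y,0)\otimes e_3 .
\end{gather*}
Define $\cN(u,p,h)=(\cN_1,\cN_2,\cN_3)$ by
\begin{align*}
\langle\cN_1,\varphi\rangle&=\langle u_t,\varphi\rangle+\iint\Big(\tfrac13\sym(\nabla_\delta u\,M)-pI-u\otimes w\Big):\nabla_\delta\varphi\,M\dd y\dd m\\
&\quad+2k\int\Big(\frac{\jb q}{h^2}\Gamma_r\varphi+\frac h{\jb q}\big(q\,\delta\pa_m\Gamma_r\varphi+\delta\pa_m\Gamma_3\varphi+\pa_m\overline{\varphi_3}\big)\Big)\dd m,\\
\cN_2&=\delta^{-1}\diver_yu'+h^3\pa_mu_3-q\,\delta^{-1}y\cdot\nabla_yu_3,\\
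\cN_3&=h_t-\Gamma_ru+q\,\Gamma_3u .
\end{align*}

\begin{lemma}\label{lem:ref}
A smooth $m$-periodic solution of $\cN=0$ defines a solution of \eqref{NS}--\eqref{units} with $\eps=\delta$, through the map $(y,m)\mapsto(\delta hy,z)$, where $z_m=h^{-2}$ and $z_t=v$.
\end{lemma}
\begin{proof}
We have $\overline{\cN_2}+2\cN_3=2h_t+h^3v_m$. Thus $(h^{-2})_t=v_m$, so $z$ exists and its period is constant in time. The map transforms the gradient into $\nabla_\delta(\cdot)M$, and $q=R_z$. Hence $\cN_2=0$ is incompressibility and $\cN_3=0$ is the kinematic condition. The Jacobian is constant, so the relative velocity $w$ is solenoidal and tangent to the boundary. Finally, the last integral in $\cN_1$ is $\gamma/(\pi\delta^2)$ times the first variation of the area $2\pi\int R\sqrt{\mathrm dR^2+\mathrm dz^2}$. Therefore $\cN_1=0$ is the weak form of the momentum equation together with the stress condition.
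\end{proof}

For $\lambda>0$, the operator $\cN$ is covariant under the scaling
\begin{equation}\label{scal}
(u,p,h)\mapsto(\lambda^{1/2}u,\lambda p,\lambda^{-1}h)(t_0+\lambda t,y,m_0+\lambda^{5/2}m),\qquad\delta\mapsto\lambda^{1/2}\delta,
\end{equation}
its three components being multiplied by $\lambda^{3/2},1,1$. Zooming in thus makes the jet thinner.

Let $\V$ be the space of $H^1$ vector fields with norm $\|\varphi\|+\|\nabla_\delta\varphi\|$, where $\|\cdot\|$ is the $L^2$ norm. Let $\W=H^2\cap H_0^1$ with norm $\|\nabla_\delta^2f\|$. For functions of $m$, let $\|g\|_{H^s_\delta}=\|(1-\delta^2\pa_m^2)^{s/2}g\|$. For $Z=(u,p,g)$ and $\cF=(F,G,K)$ on a time interval $I$ we put
\begin{align*}
\|Z\|_{\mathbb E(I)}&=\|u\|_{L^2\V}+\|u_t\|_{L^2\V^*}+\|p\|_{L^2L^2}+\|g\|_{L^2H_\delta^{3/2}}+\|g_t\|_{L^2H_\delta^{1/2}},\\
\|\cF\|_{\mathbb F(I)}&=\|F\|_{L^2\V^*}+\|G\|_{L^2L^2}+\|G_t\|_{L^2\W^*}+\|K\|_{L^2H_\delta^{1/2}} .
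\end{align*}
If $u$ and $g$ vanish at the initial time, then
\begin{equation}\label{Linf}
\|u\|_{L^\infty L^2}+\|g\|_{L^\infty H^1_\delta}\le C\|Z\|_{\mathbb E(I)} .
\end{equation}

\subsection{Auxiliary inequalities on thin domains}
\begin{proposition}\label{prop:ineq}
With $C$ independent of $\delta$, all $\varphi\in\V$ and $f\in\W$ satisfy
\begin{gather*}
\|\nabla_\delta\varphi\|+\delta^{-1}\|\varphi-\overline{\varphi_3}e_3\|+\|\Gamma_r\varphi\|_{H_\delta^{1/2}}+\|\Gamma_3\varphi\|_{H_\delta^{1/2}}\le C\|\sym\nabla_\delta\varphi\|,\\
\delta^{-2}\|f\|+\delta^{-1}\|\nabla_\delta f\|+\|\nabla_\delta^2f\|\le C\|\Delta_\delta f\| .
\end{gather*}
\end{proposition}
\begin{proof}
Stretching $m$ reduces the claim to $\delta=1$. On a piece of the cylinder of length comparable to $1$, the mean of the skew part of $\nabla\varphi$ commutes with $O(2)$, so it vanishes. Summing Korn's inequality over such pieces bounds $\nabla\varphi$. The field $\varphi-\overline{\varphi_3}e_3$ has zero mean on each cross-section, so the Poincar\'e and trace inequalities bound the other terms. The second line is the $H^2$ estimate for the Dirichlet Laplacian.
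\end{proof}

By duality, the operators that send $u$ to $\pa_mu_3$, $\delta^{-1}\diver_yu'$ and $\delta^{-1}y\cdot\nabla_yu_3$ are uniformly bounded from $\V^*$ to $\W^*$, as well as from $\V$ to $L^2$. Also $\|G\|_{\W^*}\le C\delta^2\|G\|$.

\subsection{Basic energy estimate}
The principal part of $\cN$ at $h=1$ is the operator $\cL_0Z=(F,G,K)$ given by $G=\diver_\delta u$, $K=g_t-\Gamma_ru$ and
\[
\langle F,\varphi\rangle=\langle u_t,\varphi\rangle+\iint\big(\tfrac13\sym\nabla_\delta u-pI\big):\nabla_\delta\varphi+2k\int\delta^2g_m\,\pa_m\Gamma_r\varphi .
\]

\begin{proposition}\label{prop:flat}
Let $|I|\le1$. For every $\cF\in\mathbb F(I)$ with $G=0$ initially, there is a unique $Z\in\mathbb E(I)$ with $\cL_0Z=\cF$ and $(u,g)=0$ initially. It satisfies $\|Z\|_{\mathbb E(I)}\le C\|\cF\|_{\mathbb F(I)}$, with $C$ independent of $\delta$ and $I$.
\end{proposition}
\begin{proof}
Let $\Delta_\delta^{-1}$ be the Dirichlet inverse and $D=\|\cF\|_{\mathbb F(I)}$. By Proposition \ref{prop:ineq}, the field $\nabla_\delta\Delta_\delta^{-1}G$ is bounded by $CD$ in $L^2\V\cap H^1\V^*$. Subtracting it, we may assume $G=0$.

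For each Fourier mode in $m$, the problem restricted to solenoidal test fields is a variational parabolic problem for $(u,g)$, which Galerkin's method solves uniquely. The map $\varphi\mapsto\varphi-\nabla_\delta\Delta_\delta^{-1}\diver_\delta\varphi$ is a bounded projection of $\V$ onto the solenoidal fields, and it does not change $\iint u\cdot\varphi$. So $u_t$ is defined on all of $\V$. The pressure exists because $\diver_\delta:\V\to L^2$ is onto. The following estimates are made mode by mode and then summed.

Test with $u$, add the $L^2$ estimate for $g_t=\Gamma_ru+K$, and use Proposition \ref{prop:ineq}. This gives
\[
J^2:=\|u\|_{L^\infty L^2}^2+\|u\|^2_{L^2\V}+\|g\|^2_{L^\infty H^1_\delta}\le CD\big(D+\|g\|_{L^2H_\delta^{3/2}}\big),
\]
and $\|g_t\|_{L^2H^{1/2}_\delta}\le C(J+D)$. Let $\varkappa$ be $\delta$ times the axial frequency, and define
\[
\hat\varphi=\delta\hat g\,|y|^{|\varkappa|}\big(|\varkappa|y,\ i(|\varkappa|+2)\operatorname{sgn}\varkappa\big)\quad\text{for }|\varkappa|\ge1,\qquad\hat\varphi=0\quad\text{otherwise}.
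\]
This field is solenoidal, and $\Gamma_r\hat\varphi=|\varkappa|\hat g$ for $|\varkappa|\ge1$. Moreover $\|\varphi\|\le C\|g\|_{H_\delta^{1/2}}$ and $\|\varphi\|_\V\le C\|g\|_{H_\delta^{3/2}}$. Testing with it and integrating $\langle u_t,\varphi\rangle$ by parts in time, we get $\|g\|_{L^2H_\delta^{3/2}}\le C(J+D)$. Hence $J\le CD$. The test field $\nabla_\delta\Delta_\delta^{-1}p$ is annihilated by $u_t$ and yields $\|p\|_{L^2L^2}\le CD$. The equation then bounds $u_t$.
\end{proof}

\section{The self-similar profile --- proof of Theorem \ref{tm:profile}}\label{sec:profile}

Put $E=\frac12H^4V'$ and $\Lambda=E+kH$. Then \eqref{ss} solves \eqref{ED} if and only if
\begin{equation}\label{ode}
\tfrac52\xi H'=H-\frac EH,\qquad V'=\frac{2E}{H^4},\qquad\Lambda'=\tfrac12V+\tfrac52\xi V' .
\end{equation}
We take $H(0)=E(0)=1$ and $3\le k\le\frac{11}2$. Note that
\begin{equation}\label{Vid}
V=V(0)+\tfrac52\xi H^{-2}-\tfrac12\int_0^\xi H^{-2}.
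\end{equation}
We shall shoot from $\xi=0$ in both directions.

\subsection{Local solutions}
Write $H=1+a_1\xi+a_2\xi^2+\cdots$. Insert $E=H^2-\frac52\xi HH'$ and \eqref{Vid} into the last equation of \eqref{ode}. The first three orders give
\begin{equation}\label{rel}
\begin{gathered}
V(0)=(2k-1)a_1,\qquad(k-3)a_2=3+\tfrac32a_1^2,\\
(\tfrac{11}2-k)a_3=\tfrac{11}2a_1(\tfrac32-a_2).
\end{gathered}
\end{equation}
For $Y=(H,V,\Lambda)$, the system has the Briot--Bouquet form $\xi Y'=f(\xi,Y)$. The Jacobian $f_Y$ at $\xi=0$ has eigenvalues $0$, $0$ and $\frac25(k+2)\le3$. Thus $(n-f_Y)^{-1}=O(1/n)$ for $n\ge4$. By a contraction in the space of absolutely convergent power series, each choice of $(k,a_1,a_2,a_3)$ obeying \eqref{rel} determines a unique analytic solution near $0$, and this solution depends continuously on the parameters. We continue it to the right for as long as it exists with $H>0$.

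The same holds in the variable $x=\xi/\epsilon$, with $V=V(0)+\epsilon\hat V$ and Taylor coefficients $\hat a_n=\epsilon^na_n$. The first two equations keep their form, and the third becomes
\begin{equation}\label{epsode}
\Lambda_x=(k-\tfrac12)\hat a_1+\epsilon^2(\tfrac12\hat V+\tfrac52x\hat V_x).
\end{equation}
The dependence on $(k,\epsilon,\hat a_1,\hat a_2,\hat a_3)$ is continuous up to $\epsilon=0$.

\subsection{Behaviour at infinity}
For $\xi>0$ let $Q=\frac V2-\frac{2kH}{5\xi}$ and $\alpha=\frac{5\xi}{H^4}+\frac{2k}{5\xi H}$. Then
\begin{equation}\label{EQ}
E'=\alpha E+Q,\qquad Q'=\Big(\frac1{H^4}+\frac{4k}{25\xi^2H}\Big)E+\frac{6kH}{25\xi^2}.
\end{equation}
Hence the regions $\{E>0,Q>0\}$ and $\{E<0,V<0\}$ are forward invariant. A solution has \emph{type $+$} if it enters the first and \emph{type $-$} if it enters the second. The two types are mutually exclusive, and each is an open condition on the parameters.

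\begin{lemma}\label{lem:inf}
A solution of neither type exists for all $\xi\ge0$ and satisfies \eqref{symb} there.
\end{lemma}
\begin{proof}
All bounds below are for $\xi$ away from $0$. Suppose first that $E>0$ throughout. Then $H\xi^{-2/5}$ decreases, $V$ increases, and $V\le4kH/(5\xi)$ because $Q\le0$. So $V$ has bounded variation. Since $(\xi^{4/5}H^{-2})'=\frac25\xi^{-1/5}V'$, we get $H\asymp\xi^{2/5}$.

Suppose next that $E$ has a zero. If $Q\ge0$ at a zero of $E$, then \eqref{EQ} gives type $+$. So $E'<0$ at every zero, and $E<0$ after the first one. From there on, $H\xi^{-2/5}$ increases, while $V$ decreases and stays nonnegative. The function $W=V+HH'>0$ satisfies
\[
(\xi^{1/5}W)'=\tfrac{2k}5\xi^{-4/5}H'\le\tfrac{2k}5\xi^{-4/5}W/H\le C\xi^{-7/5}(\xi^{1/5}W).
\]
Thus $HH'\le W\le C\xi^{-1/5}$, and again $H\asymp\xi^{2/5}$.

In both cases $V$ is bounded, so $\Lambda=k+1+\frac52\xi V-2\int_0^\xi V=O(\xi)$ and the solution is global. Since $\alpha\asymp\xi^{-3/5}$, integration from infinity gives the following rule: \emph{if $f$ grows at most polynomially and $f'=\alpha f+O(\xi^a)$, then $f=O(\xi^{a+3/5})$.} Hence $E=O(\xi^{3/5})$. Integrating $(\xi^{1/5}V)'=\frac25\xi^{-4/5}\Lambda'$ by parts gives $V=O(\xi^{-1/5})$. The rule now gives $E=O(\xi^{2/5})$.

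Assume that $E^{(i)}=O(\xi^{2/5-i})$ for $i<j$. By \eqref{ode}, the bounds \eqref{symb} hold up to order $j$. By \eqref{EQ}, $E^{(j)}$ grows at most polynomially and $(E^{(j)})'=\alpha E^{(j)}+O(\xi^{-1/5-j})$. The rule closes the induction.
\end{proof}

\subsection{Four families of solutions}
\begin{lemma}\label{lem:four}
Let \eqref{rel} hold with $3<k\le\frac{11}2$.
\begin{enumerate}[(a)]
\item If $a_1=0$ and $a_3\ge0$, the solution has type $-$.
\item If $a_1=\frac7{10}$, it has type $+$.
\item If $-\frac7{10}\le a_1\le0$ and $k$ is close enough to $3$, it has type $-$.
\item If $-\frac7{10}\le a_1\le0$, $k\ge k_1>3$ and $-a_3$ is large enough in terms of $k_1$, it has type $+$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) Here $V(0)=0$ and $a_2=3/(k-3)$. Put $\eta=H-1$ and $\Xi=4-3H-E$. Near $0$ we have $\Xi=\frac52a_3\xi^3+O(\xi^4)$. If $a_3=0$, the next order of the recursion is $(k-8)a_4=4a_2^2-\frac{28}3a_2$, and the coefficient of $\xi^4$ in $\Xi$ is
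\[
5a_4+4a_2^2=\frac{104\,a_2}{3(8-k)}>0 .
\]
So $\Xi,\eta>0$ for small $\xi>0$. As long as $\Xi>0$,
\[
\tfrac52\xi HH'>\eta(5+\eta).
\]
Thus $\eta$ increases and $\xi/\omega(\eta)$ decreases, where $\omega(\eta)=\sqrt\eta\,(1+\eta/5)^2$. In particular $\xi^2\le\omega(\eta)^2/a_2$. By \eqref{Vid}, $V\le2\xi H^{-2}$, so
\[
\Lambda'\le\xi H^{-4}(H^2+5E)\le\xi H^{-4}(6-13\eta+\eta^2).
\]
For $0<\eta\le9$ these bounds give
\[
\frac{\Lambda'}{H'}\le\frac{(1+\eta/5)^3\,(6-13\eta+\eta^2)_+}{2a_2(1+\eta)^3}<\frac3{a_2}=k-3 .
\]
Hence $\Xi'=(k-3)H'-\Lambda'>0$. In this range $\xi$ is bounded and $(V,\Lambda)$ solves a linear system with bounded coefficients. So the solution reaches $\eta=9$ at some $\xi_9$, with $\Xi>0$ throughout. At that point $E<0$. Integrating by parts in \eqref{Vid},
\begin{align*}
V(\xi_9)=\frac{2\xi_9}{100}-\int_0^9\frac{\xi(\eta)\dd\eta}{(1+\eta)^3}
&\le\frac{\xi_9}{\omega(9)}\Big(\frac{\omega(9)}{50}-\int_0^9\frac{\omega(\eta)\dd\eta}{(1+\eta)^3}\Big)\\
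&=\frac{\xi_9}{588}\Big(\frac{36}5-10\arctan3\Big)<0 .
\end{align*}

(b) Let $d=k^2/(k+1)$. For $3\le k\le\frac{11}2$ we have $V(0)=\frac7{10}(2k-1)\ge\frac32d$. Minimizing $V'=2(\Lambda-kH)H^{-4}$ over $H>0$ gives $V'\ge-27k^4/(128\Lambda^3)$ whenever $\Lambda>0$. As long as $\Lambda\ge k+1+\frac38d\,\xi$, it follows that
\[
V\ge\tfrac32d-\tfrac9{32}d=\tfrac{39}{32}d,\qquad\tfrac52\xi V'\ge-\tfrac5{24}d,\qquad\Lambda'\ge(\tfrac{39}{64}-\tfrac5{24})d>\tfrac38d .
\]
These inequalities therefore persist, and $V>d$ throughout. This excludes type $-$ and contradicts \eqref{symb}. By Lemma \ref{lem:inf}, the type is $+$.

(c) Use \eqref{epsode} with $\epsilon=a_2^{-1/2}$. As $k\downarrow3$, we have $\epsilon\to0$ and $(\hat a_1,\hat a_2,\hat a_3)\to(0,1,0)$, uniformly in $a_1$. The limit solution has $\Lambda\equiv4$ and $x=\omega(H-1)$. The last computation in (a), now with equality, shows that $E<0$ and $\hat V<0$ at $x=\omega(9)$. These inequalities persist for $k$ near $3$. Since $V(0)\le0$, the type is $-$.

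(d) Take $\epsilon=|a_3|^{-1/3}$. As $a_3\to-\infty$, \eqref{rel} gives $k\to\frac{11}2$ and $(\hat a_1,\hat a_2,\hat a_3)\to(0,0,-1)$. In the limit $\Lambda\equiv k+1$ and $\frac52xHH_x=(H-1)(H+k+1)$, so $H$ decreases to zero. Hence for large $-a_3$ there is $\xi_1<\frac1{20}$ at which $H<\frac12$, $\Lambda>k$ and $V>-8$.

As long as $H\le\frac12$ and $\Lambda\ge k-1$, we have $E\ge\frac12$. Then $V$ increases, $\Lambda'>-4$ and $\xi(H^2)'\le-\frac15$. So both conditions persist for $\xi\le\frac14$, and the solution ceases to exist before $e^{5/4}\xi_1<\frac14$, with $E>0$ to the end. By Lemma \ref{lem:inf}, the type is $+$.
\end{proof}

\subsection{Matching the two sides}
The reflection $(H,V,E)(\xi)\mapsto(H,-V,E)(-\xi)$ preserves \eqref{ode} and changes the signs of $a_1$ and $a_3$. We need parameters for which neither the solution nor its reflection has a type.

Fix $k_1\in(3,4)$ for which Lemma \ref{lem:four}(c) holds. Let $a_3^*(a_1)$ be the value of $a_3$ given by \eqref{rel} at $k=k_1$. For large $M_0$, let $\mathcal Q$ be the compact set of solutions $(k,a_1,a_2,a_3)$ of \eqref{rel} with
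\[
k_1\le k\le\tfrac{11}2,\qquad0\le a_1\le\tfrac7{10},\qquad a_3\ge a_3^*(a_1),\qquad k+a_3\le M_0 .
\]
For fixed $a_1>0$, the function $\frac{11}2a_1(\frac32-a_2)$ is concave in $k$. At $k=\frac{11}2$ it equals $\frac{33}{10}a_1(\frac12-a_1^2)>0$. Hence $a_3$ is strictly increasing in $k$ and tends to $+\infty$ as $k\uparrow\frac{11}2$. For $a_1=0$, the fibre of $\mathcal Q$ is the union of the segments $\{a_3=0\}$ and $\{k=\frac{11}2,\ a_3\ge0\}$. Consequently $(a_1,k+a_3)$ maps $\mathcal Q$ bijectively, hence homeomorphically, onto the curvilinear rectangle
\[
\{(a_1,\varsigma):\ 0\le a_1\le\tfrac7{10},\ k_1+a_3^*(a_1)\le\varsigma\le M_0\}.
\]

Let $O_\pm\subset\mathcal Q$ be the disjoint open sets on which the solution has type $\pm$, and put
\[
f_1=\operatorname{dist}(\cdot,\mathcal Q\setminus O_+)-\operatorname{dist}(\cdot,\mathcal Q\setminus O_-).
\]
Define $f_2$ in the same way from the reflected solution. By Lemma \ref{lem:four}, $f_1<0$ on the side $a_1=0$ and $f_1>0$ on the side $a_1=\frac7{10}$. Likewise $f_2<0$ on the side $k=k_1$ and $f_2>0$ on the side $k+a_3=M_0$. The Poincar\'e--Miranda theorem gives a common zero. It has $a_1>0$, and hence $k<\frac{11}2$. Lemma \ref{lem:inf}, applied on both sides, completes the proof of Theorem \ref{tm:profile}. \qed

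\section{Error estimates --- proof of Theorem \ref{tm:main}}\label{sec:EE}

Fix $k,H,V$ from Theorem \ref{tm:profile}, and the numbers $n$ and $\kappa\in(0,\frac14)$ from Proposition \ref{prop:semi}. We solve $\cN=0$ with $\delta=\eps$ and $m\in\R/4\mathbb Z$, which we identify with $[-2,2]$. The parameters introduced below are chosen in the order $\ell,r,N,T,\eps$. Constants never depend on $T$, $\eps$ or the final time $t_1$.

\subsection{Construction of approximate solutions and error equation}
Let
\[
\sigma(t,m)=(|t|^5+m^2)^{1/5}.
\]
By \eqref{symb} we have $h^*\asymp\sigma$. Using \eqref{ED} for the time derivatives,
\begin{equation}\label{symb2}
|\pa_t^i\pa_m^jh^*|\le C\sigma^{1-i-5j/2},\qquad|\pa_t^i\pa_m^jv^*|\le C\sigma^{-1/2-i-5j/2}.
\end{equation}
In particular $(h^*,v^*)$ is smooth up to $t=0$ for $m\ne0$.

Choose periodic $(h_0,v_0)$ that equals $(h^*,v^*)|_{t=0}$ for $0<|m|\le1$ and is smooth, with $h_0>0$, for $m\neq0$. Let $(h_1,v_1)$ be the right-hand side of \eqref{ED} evaluated at $(h_0,v_0)$. Take a cutoff $\chi_0\in C_c^\infty(-1,1)$ equal to $1$ on $[-\frac12,\frac12]$, and a small smooth function $\vartheta(t)$ equal to $t$ near $0$. For $-3\le t<0$ put
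\[
(\ha,\va)=\chi_0\,(h^*,v^*)+(1-\chi_0)\big((h_0,v_0)+\vartheta(t)(h_1,v_1)\big).
\]
This pair satisfies $\ha\asymp\sigma$ and \eqref{symb2}. Its residual in \eqref{ED} is smooth, is supported in $|m|\ge\frac12$, and vanishes at $t=0$. With the strain rate $\ea=\ha^2\va_m$, the approximate solution is
\[
\Za=(\mathsf u,\mathsf p,\ha),\qquad\mathsf u=(-\tfrac\delta2\ha\ea\,y,\ \va),\qquad\mathsf p=\frac k\ha-\frac\ea6 .
\]

We look for a solution $\Za+Z$ with $Z=(u,p,g)$, and from now on $v=\overline{u_3}$ refers to the error. After the scaling \eqref{scal} with $\lambda=\sigma$, and up to smooth terms of size $O(\delta)$, the approximate solution has $q=0$, $w=0$ and $M=A:=\diag(\ha^{-1},\ha^{-1},\ha^2)$. To the same accuracy, its gradient, its stress and the variation of $M$ are
\begin{gather*}
\nabla_\delta\mathsf u=\diag\big(-\tfrac12\ha\ea,-\tfrac12\ha\ea,\ \ea\ha^{-2}\big),\qquad
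\mathsf S=\diag\big(-k\ha^{-1},-k\ha^{-1},\ \tfrac12\ea-k\ha^{-1}\big),\\
\dot M=g\diag(-\ha^{-2},-\ha^{-2},2\ha)-\ha\,\delta g_m\,(y,0)\otimes e_3 .
\end{gather*}
Insert these values in the derivative of $\cN$ and omit the convective term. The result is the operator $\cL Z=(F,G,K)$ given by
\begin{equation}\label{L}
\begin{aligned}
\langle F,\varphi\rangle&=\langle u_t,\varphi\rangle+\iint\big(\tfrac13\sym(\nabla_\delta u\,A)-pI\big):\nabla_\delta\varphi\,A+2k\int\ha^3\delta^2g_m\,\pa_m\Gamma_r\varphi\\
&\quad+\int g\,\big(c_1\Gamma_r\varphi+c_2\,\pa_m\overline{\varphi_3}\big)+\int\delta g_m\,\mathcal T\varphi,\\
G&=\delta^{-1}\diver_yu'+\ha^3\pa_mu_3+3\ea g,\qquad K=g_t-\Gamma_ru .
\end{aligned}
\end{equation}
Here $c_1=\frac13\ea\ha^{-2}-2k\ha^{-3}$ and $c_2=\frac53\ea\ha$. The function $\mathcal T\varphi$ is a combination of the moments $\overline{y_i(\nabla_\delta\varphi)_{jl}}$, with coefficients that are smooth functions of $(\ha,\ea)$. The operator $\cL$ is covariant under \eqref{scal}. We put
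\[
\cR(Z)=\cN(\Za+Z)-\cN(\Za)-\cL Z .
\]

\noindent{\em Norms.} Errors and data are defined for $t<t_1$, where $-T/2<t_1\le0$, and vanish for $t<-T$. For $P=(t_0,m_0)$ with $-T\le t_0<t_1$, let $Z^P$ and $\cF^P$ be their rescalings \eqref{scal} with $\lambda=\sigma(P)$. The rescaled thickness is
\[
\delta=\eps\,\sigma(P)^{1/2}\le C\eps .
\]
By \eqref{symb2}, the rescaled $\ha$, $1/\ha$ and $\va$ are bounded with all derivatives on a fixed box $[-c,0]\times[-c,c]$, uniformly in $P$. For small $\ell,r$ let $\chi\in C_c^\infty(-2r,2r)$ equal $1$ on $[-r,r]$. For $|a|\le1$ define
\begin{gather*}
[Z]_{j,a}=\sup_P\sigma(P)^{-a}\|\chi\,\pa_m^jZ^P\|_{\mathbb E(-\ell,0)},\qquad\|Z\|_{j,a}=\sum_{i\le j}[Z]_{i,a},\\
|Z|_a=\sup_P\sigma(P)^{-a}\|\chi\,(g^P,v^P)\|_{L^2(-\ell,0;H^1)},\qquad\tn Z=\|Z\|_{N,\kappa}+\|Z_t\|_{N,\kappa-1}.
\end{gather*}
The norms of $\cF$ are defined in the same way from $\mathbb F$. Boxes of other small fixed sizes give equivalent norms, by a covering argument.

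Let $\theta_T(t)=\theta(t/T)$, where $\theta$ is smooth, $\theta=0$ on $(-\infty,-1]$ and $\theta=1$ on $[-\frac12,0]$.

\begin{lemma}\label{lem:res}
Let $N\ge4$. Then $\tn{\theta_T\cN(\Za)}\le C(\sqrt T+\eps/T)$. The map $\cR$ is smooth on a fixed ball $\tn Z\le c$, and $\|\cR'(Z)\|\le C(\eps+\tn Z)$ there.
\end{lemma}
\begin{proof}
We work on one rescaled box, and $O(\delta)$ refers to the local norms. For the approximate solution, the stress term and the surface term of $\cN_1$ are, up to $O(\delta)$,
\[
\int\big(-2k\ha^{-2}\Gamma_r\varphi+(\tfrac12\ea\ha^2-k\ha)\pa_m\overline{\varphi_3}\big)
\quad\text{and}\quad
\int\big(2k\ha^{-2}\Gamma_r\varphi+2k\ha\,\pa_m\overline{\varphi_3}\big).
\]
Hence $\cN(\Za)=(r_2e_3,0,r_1)+O(\delta)$, where $(r_1,r_2)$ is the residual in \eqref{ED}. Since $r_i=O(|t|)$, the functions $\theta_Tr_i$ and $\pa_t(\theta_Tr_i)$ are bounded with all their $m$-derivatives. They live where $\sigma\asymp1$, during a time $T$. As $\delta\le C\eps\sigma^\kappa$, the first claim follows.

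Let $H^{N,s}$ have the norm $\|g\|_{H^N}+\delta^s\|g\|_{H^{N+s}}$. The spaces
\[
H^1_tH^{N,3/2}\cap H^2_tH^{N,1/2}\qquad\text{and}\qquad\mathbb A=H^1_tH^{N,1/2}\cap H^2_tH^{N-1}
\]
are algebras, uniformly in $\delta$. The first is the local space of $g$. The map $h\mapsto(h,q)=(h,\frac13\delta\pa_mh^3)$ is a bounded polynomial from it to $\mathbb A^2$. The coefficients of $\cN$ are analytic functions of $(h,q)$, so they depend smoothly on $g$ with values in $\mathbb A$. It remains to check the products.

The stress lies in $H^1_tH^N_m(L^2_y)$, on which $\mathbb A$ acts by multiplication. The surface term and $q\Gamma_3u$ require products in $H^1_tH^{N,1/2}$, by Proposition \ref{prop:ineq}. The nonlinear terms of $\cN_2$ have the form $c\,Du$, where $c\in\mathbb A$ and $D$ is one of the operators listed after Proposition \ref{prop:ineq}. Only their second time derivative needs comment. Let $\W_y=H^2\cap H^1_0(B)$, with norm $\delta^{-2}\|\Delta_y\cdot\|$. The space of functions with $N$ derivatives in $\W^*$ is $H^N_m(\W_y^*)+H^{N-2}_m(L^2_y)$. Multiplication by $c\in L^\infty_tH^N$ preserves both summands, which controls $c\,Du_{tt}$. The terms $c_tDu_t$ and $c_{tt}Du$ lie in $L^2_tH^{N-1}_m(L_y^2)$. Finally, the linear map $(u,h)\mapsto w$ has norm $O(\delta)$ into $H^1_tH^N_m(H^1_y)$, and $H^1_y\subset L^4_y$. So the convective term is $O(\delta)$, together with its derivatives.

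Thus $\cN''$ is uniformly bounded near $\Za$, and $\cN'(\Za)-\cL=O(\delta)$ by the definition of $\cL$. Multiply by $\sigma(P)^{-\kappa}$ and use that $\sigma$ is bounded.
\end{proof}

\subsection{Identification of the reduced error equation}
For $f=(f_1,f_2)(t,m)$ write $\iota f=(f_2e_3,0,f_1)$.

\begin{lemma}\label{lem:red}
Let $\cL Z=\cF+\iota f$. On each rescaled box,
\begin{align}
\overline p&=-\tfrac16\ha^2v_m-\big(\tfrac13\ea\ha^{-1}+k\ha^{-2}\big)g+\mathcal O,\label{red0}\\
g_t&=-\tfrac12\ha^3v_m-\tfrac32\ea g+f_1+\mathcal O,\label{red1}\\
v_t&=\big(\tfrac12\ha^4v_m+(k+2\ea\ha)g\big)_m+f_2+\mathcal O,\label{red2}
\end{align}
where each $\mathcal O$ is bounded in $L^2_tH^{N-3}_m$ by $C\sigma(P)^a(\|\cF\|_{N,a}+\eps\|Z\|_{N,a})$.
\end{lemma}
\begin{proof}
Averaging the divergence equation gives $2\Gamma_ru=\overline G-\ha^3v_m-3\ea g$, and hence \eqref{red1}. Next, test with $\varphi=\Psi(m)(\delta y,0)$, which annihilates $f_2e_3$. The inertial term is $\Psi$ paired with
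\[
\delta\,\pa_t\overline{u'\cdot y}=\tfrac12\delta^2\,\pa_t\,\overline{(1-|y|^2)(G-\ha^3\pa_mu_3-3\ea g)} .
\]
The function $\Psi_1=\delta^2(1-|y|^2)\Psi$ satisfies $\|\Psi_1\|_\W\le C\|\Psi\|_{H^2}$ and $\|\pa_m(\ha^3\Psi_1)e_3\|_\V\le C\delta\|\Psi\|_{H^2}$. So the inertial term obeys the bound for $\mathcal O$, even in $L^2_tH^{N-2}_m$. The same is true of the term with $F$, and of the shear, curvature and $\mathcal T$ terms, which carry a factor $\delta$. What remains is
\[
2\ha^{-1}\big(\tfrac13\ha^{-1}\Gamma_ru-\overline p\big)+c_1g .
\]
This proves \eqref{red0} with an error in $L^2_tH^{N-2}_m$. Testing with $\Psi(m)e_3$ gives
\[
v_t=\big(\tfrac13\ha^4v_m-\ha^2\overline p+c_2g\big)_m+f_2+\mathcal O,
\]
and \eqref{red2} follows.
\end{proof}

Apart from $f$ and $\mathcal O$, the system \eqref{red1}--\eqref{red2} is the linearization of \eqref{ED}.

\subsection{Basic error estimate}
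The whole three-dimensional error is controlled by a low norm of the two reduced unknowns.

\begin{proposition}\label{prop:basic}
There are $\ell,r>0$ and $N\ge n+3$ such that, for all small $T$ and $\eps$, all $|a|\le1$ and all $Z$ with $\|Z\|_{N,a}<\infty$,
\[
\|Z\|_{N,a}\le C\big(\|\cL Z\|_{N,a}+|Z|_a\big).
\]
\end{proposition}
\begin{proof}
\emph{Step 1: frozen coefficients.} In the variables rescaled at $P$, let $I=(-3\ell,0)$. Let $Y$ be supported in $|m|\le2r$ and have zero initial values. Let $\cL_P$ be obtained from $\cL$ by freezing $\ha$ at the origin and deleting the terms with $c_1,c_2,\mathcal T,\ea$. A further bounded rescaling turns $\cL_P$ into $\cL_0$. The deleted terms gain a factor $\sqrt\ell$ by \eqref{Linf}, or $\delta^2$ in the norm of $G_t$. The oscillation of $\ha$ is $O(\ell+r)$. Terms in which $\ha$ is differentiated gain a factor $\delta$, by Proposition \ref{prop:ineq} and the definition of $H^s_\delta$. Hence
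\[
\|(\cL-\cL_P)Y\|_{\mathbb F(I)}\le\big(C(\sqrt\ell+r)+C_r\delta\big)\|Y\|_{\mathbb E(I)} .
\]
Fix a small $\ell$ and put $r=\ell^5$. For small $\eps$, Proposition \ref{prop:flat} gives
\begin{equation}\label{base}
\|Y\|_{\mathbb E(I)}\le C_0\|\cL Y\|_{\mathbb F(I)} .
\end{equation}

\emph{Step 2: highest derivative.} Let $\theta_1(t)$ vanish near $-3\ell$ and equal $1$ on $[-2\ell,0]$. Apply \eqref{base} to $Y=\theta_1\chi\,\pa_m^NZ^P$. The commutator $[\cL,\pa_m^N]Z^P$ is controlled by $\|Z\|_{N-1,a}$. So is $[\cL,\chi]\pa_m^NZ^P$. Indeed, in each of its terms a derivative $\pa_m$ in \eqref{L} has fallen on $\chi$. Either the unknown then carries one derivative less, or the test function does and we integrate by parts once.

The commutator with $\theta_1$ is $\theta_1'\chi\,\pa_m^N(u^P,0,g^P)$. It is supported in $[-3\ell,-2\ell]\times[-2r,2r]$. At the corresponding points $P'$,
\[
\sigma(P')^5/\sigma(P)^5\ge1+(2\ell)^5-4r=:c_*>1 .
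\]
This support is covered by boxes based at such points $P'$, in a number that does not depend on $N$. Converting $\pa_m^N$ from the units of $P'$ to those of $P$ produces the factor $(\sigma(P)/\sigma(P'))^{5N/2}$. Therefore
\[
[Z]_{N,a}\le C_1c_*^{-N/2}[Z]_{N,a}+C_N\big(\|\cL Z\|_{N,a}+\|Z\|_{N-1,a}\big),
\]
with $C_1$ independent of $N$. Fix $N\ge n+3$ with $C_1c_*^{-N/2}\le\frac12$. The norm of $\mathbb E$ is diagonalized by the Fourier transform in $m$, so intermediate derivatives can be interpolated. We obtain
\begin{equation}\label{top}
\|Z\|_{N,a}\le C\big(\|\cL Z\|_{N,a}+[Z]_{0,a}\big).
\end{equation}

\emph{Step 3: lowest derivative.} Apply \eqref{base} to $\theta_1\chi Z^P$. The commutator has four kinds of terms.
\begin{itemize}
\item Terms containing $g$ are bounded by $\|g\|_{L^2H^1}$.
\item Terms containing the undifferentiated $u$ are bounded by $\|v\|+C\delta\|u\|_\V$ in $L^2_t$.
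\item With $S=\frac13\sym(\nabla_\delta u\,A)-pI$, there is the term $\iint\ha^2\chi'\,Se_3\cdot\varphi$. Replacing $\varphi$ by $\overline{\varphi_3}e_3$ costs $C\delta\|S\|\|\varphi\|_\V$, and leaves only $\overline{S_{33}}=\frac13\ha^2v_m-\overline p$.
\item In $G_t$ there is the term $\ha^3\chi'\pa_tu_3$. Its $\W^*$ norm is at most $C\delta\|u_t\|_{\V^*}$.
\end{itemize}
All norms here are local. With \eqref{red0}, we get
\[
[Z]_{0,a}\le C\big(\|\cL Z\|_{N,a}+|Z|_a+\eps\|Z\|_{N,a}\big).
\]
Insert this in \eqref{top} and take $\eps$ small.
\end{proof}

\subsection{Solution of the linear error equation}
We use the space $X$, the operator $\cA$ and the finite-rank projection $\Pi$ of Appendix \ref{app}. By density, there is a subspace $X_0\subset C_c^\infty(\R)^2$ that $\Pi$ maps bijectively onto $\Pi X$. Choose $0\le\varpi\in C_c^\infty(0,\frac12)$ with integral $1$, supported so close to $0$ that $\int\varpi(s)e^{-s\cA}\dd s$ is invertible on $\Pi X$. Put $s=-\log|t|$ and $s_0=-\log T$. For $\beta\in X_0$ let
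\[
f^\beta=\varpi(s-s_0)\big(\beta_1(\xi),\ |t|^{-3/2}\beta_2(\xi)\big).
\]
This force vanishes for $t\ge-T/2$, and $\tn{\iota f^\beta}\le CT^{-\kappa}\|\beta\|_X$. Its only role is to prepare the data at time $-T/2$.

\begin{proposition}\label{prop:inv}
Let $t_1=0$, and let $T,\eps$ be small. There is a linear map $\cF\mapsto(Z,\beta)$, with $\beta\in X_0$, such that $\cL Z=\cF+\iota f^\beta$ and $\tn Z\le C\tn\cF$.
\end{proposition}
\begin{proof}
First let $t_1<0$ and $s_1=-\log|t_1|$. Take $\chi_1\in C_c^\infty(-\frac12,\frac12)$ equal to $1$ on $[-\frac14,\frac14]$, and put
\[
x(s,\xi)=\chi_1(m)\big(|t|^{-1}g,\ |t|^{1/2}v\big).
\]
We solve
\begin{equation}\label{bvp}
\cL Z=\cF+\iota f^\beta,\qquad\Pi x(s_1)=0 .
\end{equation}

\emph{Step 1: a priori estimate.} Let $D=\|\cF\|_{N,\kappa}+(\eps+\sqrt T)\|Z\|_{N,\kappa}$. For small $T$ we have $\chi_1f^\beta=f^\beta$, and Lemma \ref{lem:red} gives
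\[
x_s=\cA x+\varpi(s-s_0)\beta+j(s),\qquad x(s_0)=0,\qquad\|j\|_{L^2(s,s+1;X)}\le CDe^{-\kappa s},
\]
where $j$ is extended by zero past $s_1$. To check the last bound, split $\R$ into dyadic regions of $b=\sigma/|t|=\jb\xi^{2/5}$. In the norm of $X$, both components of $j$ equal $b^{-3/2}$ times the rescaled errors $\mathcal O$. Also $\mathrm ds$ is $b$ times the rescaled time element. So one region contributes $CD^2b^{-2}(b|t|)^{2\kappa}$ to the squared norm, and these contributions are summable. The commutators with $\chi_1$ lie where $\sigma\asymp1$. They contribute $C|t|^2\|Z\|_{N,\kappa}^2\le CD^2|t|^{2\kappa}$.

The condition $\Pi x(s_1)=0$ reads
\[
\int_{s_0}^{s_1}e^{-(s-s_0)\cA}\,\Pi\big(\varpi(s-s_0)\beta+j(s)\big)\dd s=0 .
\]
By Proposition \ref{prop:semi}, $\|\beta\|_X\le CDT^\kappa$. Now apply Duhamel's formula to $\Pi x$ backward from $s_1$, and to $(1-\Pi)x$ forward from $s_0$. This gives $\|x(s)\|_X\le CD|t|^\kappa$.

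On a box contained in $|m|\le\frac14$, the $H^1$ norm of $(g^P,v^P)$ at time $t$ is at most $C(\sigma(P)/|t|)^{1/2}\|x(s)\|_X$. Its squared $L^2$ norm in rescaled time is therefore at most
\[
CD^2\int_0^{C\sigma(P)}\tau^{2\kappa-1}\dd\tau\le CD^2\sigma(P)^{2\kappa}.
\]
On the other boxes $\sigma\asymp1$, and \eqref{Linf} bounds the $L^2H^1$ norm by $C\sqrt T\|Z\|_{N,\kappa}$. Hence $|Z|_\kappa\le CD$, and Proposition \ref{prop:basic} gives $\|Z\|_{N,\kappa}\le CD$. For small $T$ and $\eps$ we conclude that
\begin{equation}\label{apriori}
\|Z\|_{N,\kappa}+T^{-\kappa}\|\beta\|_X\le C\|\cF\|_{N,\kappa}.
\end{equation}

\emph{Step 2: existence.} For $t_1<0$, the norms $\|\cdot\|_{N,\kappa}$ are equivalent to unweighted Hilbert norms, and the map $Z\mapsto(g,v)\in L^2H^1$ is compact. By Proposition \ref{prop:basic}, $\cL$ is semi-Fredholm.

We deform $\cL$ in two stages. First replace $t$ by $t-t'$ in its coefficients and in $\sigma$, with $t'$ running from $0$ to $1$. At the end of this stage $\sigma\asymp1$. Then move $\ha$ linearly to $1$, and $c_1,c_2,\mathcal T,\ea$ linearly to $0$. The proof of Proposition \ref{prop:basic} applies along the whole path. It uses only the uniform bounds on the rescaled coefficients, and \eqref{red0} holds with other bounded coefficients. The path ends at $\cL_0$, which is invertible by Proposition \ref{prop:flat}. So $\cL$ has index $0$.

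Since $\dim X_0=\dim\Pi X$, problem \eqref{bvp} also has index $0$. It is injective by \eqref{apriori}, hence uniquely solvable.

\emph{Step 3: time derivative.} We have $\cL Z_t=\pa_t(\cF+\iota f^\beta)-\cL_tZ$, where $\cL_t$ has the differentiated coefficients. By \eqref{symb2} and the definition of $\mathbb E$,
\[
\|\cL_tZ\|_{N,\kappa-1}+|Z_t|_{\kappa-1}\le C\|Z\|_{N,\kappa}.
\]
Apply Proposition \ref{prop:basic} with $a=\kappa-1$, first to backward difference quotients and then to $Z_t$. This gives $\tn Z\le C\tn\cF$.

All bounds are uniform in $t_1$. Let $t_1\uparrow0$ along a fixed ultrafilter and take weak limits on compact time intervals. The limit is linear in $\cF$ and has the stated properties.
\end{proof}

\subsection{The nonlinear problem}
Let $\mathcal S\cF=Z$ be the operator of Proposition \ref{prop:inv}. Fix a small $\rho>0$. Take $T$ small, and then $\eps/T$ small. By Lemma \ref{lem:res}, the map
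\[
Z\mapsto-\mathcal S\big(\theta_T\cN(\Za)+\cR(Z)\big)
\]
is a contraction of the ball $\tn Z\le\rho$. Its fixed point satisfies
\begin{equation}\label{fix}
\cL Z+\cR(Z)=\iota f^\beta-\theta_T\cN(\Za)
\end{equation}
for some $\beta\in X_0$. For $t\ge-T/2$, this says that $\cN(\Za+Z)=0$. By Sobolev embedding,
\begin{equation}\label{point}
|g|\le C\rho\,\sigma^{1+\kappa},\qquad|v|\le C\rho\,\sigma^{-1/2+\kappa}.
\end{equation}
In particular $h=\ha+g\asymp\sigma$.

\subsection{Regularity and asymptotics}
Fix $t_1<0$. Apply Proposition \ref{prop:basic} to $Y$ and to $Y_t$, and use Lemma \ref{lem:res}. For small $\rho$ this gives
\[
\tn Y\le C\big(\tn{(\cL+\cR'(Z))Y}+|Y|_\kappa+|Y_t|_{\kappa-1}\big).
\]
Let $Y$ be a difference quotient of $Z$ in $m$, or a backward one in $t$. The last two terms are bounded in terms of $\tn Z$ and $t_1$. The right-hand side of \eqref{fix} and the background $\Za$ are smooth in $(t,m)$, and $\cR$ is a smooth map. So the first term is $O(1)+o(1)\tn Y$ as the step tends to zero. Hence $Z_m$ and $Z_t$ have finite norm on $t<t_1$.

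Each derivative of $Z$ in $(t,m)$ solves an equation with the same operator $\cL+\cR'(Z)$, whose right-hand side depends smoothly on lower derivatives. The argument can therefore be repeated, and all $\pa_t^i\pa_m^jZ$ have finite norm on $t<t_1$.

It follows that $h\in C^\infty$, and that all time derivatives of the velocity and the pressure lie in $H^1$ and $L^2$, respectively. At each time $t\ge-T/2$, the velocity and the pressure solve a stationary Stokes problem in a smooth domain, with smooth prescribed traction and with the inertial terms as the force. Elliptic regularity, applied repeatedly to this problem and its time derivatives, shows that they are $C^\infty$ up to the boundary. Lemma \ref{lem:ref} now yields a smooth solution of \eqref{NS} on $[-T/2,0)$.

By \eqref{point}, $z_t(t,0)=|t|^{-1/2}(V(0)+O(|t|^\kappa))$. So $z(t,0)$ has a limit as $t\uparrow0$, which we take to be $0$. Integrating $z_m=h^{-2}$ gives
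\[
z(t,|t|^{5/2}\xi)=\sqrt{|t|/6}\,\big(\zeta(\xi)+O(|t|^\kappa)\big),
\]
locally uniformly in $\xi$. Together with \eqref{point}, $\nu=\frac16$ and $\gamma/\mu=6k\eps$, this proves the two asymptotic formulas.

Finally, $|z(t,m)-z(t,0)|\asymp\int_0^{|m|}\sigma^{-2}$. This integral is at most $C\sigma^{1/2}$, and it is at least $c\sigma^{1/2}$ when $|m|\ge|t|^{5/2}$. Since $|z(t,0)|\le C|t|^{1/2}$, we obtain $h\asymp\sigma\asymp|t|+\operatorname{dist}(z,L\mathbb Z)^2$. A change of units gives Theorem \ref{tm:main} for arbitrary $\varrho,\mu,\gamma$. \qed

\appendix
\section{The linearized reduced model}\label{app}

In the variables $g=|t|x_1(s,\xi)$ and $v=|t|^{-1/2}x_2(s,\xi)$, the linearization of \eqref{ED} at $(h^*,v^*)$ is $x_s=\cA x$, where
\begin{align*}
(\cA x)_1&=-\tfrac52\xi x_1'+x_1-\tfrac12H^3x_2'-\tfrac32H^2V'x_1,\\
(\cA x)_2&=-\tfrac52\xi x_2'-\tfrac12x_2+\big(\tfrac12H^4x_2'+(k+2H^3V')x_1\big)'.
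\end{align*}
Put $b=\jb\xi^{2/5}$, $X_{1,j}=b^{-3/2}\jb\xi^jx_1^{(j)}$ and $X_{2,j}=\jb\xi^jx_2^{(j)}$. Let $X$ be the Hilbert space with norm
\[
\|x\|_X^2=\sum_{j\le n}\int\big(X_{1,j}^2+X_{2,j}^2\big)\frac{\mathrm d\xi}{\jb\xi}.
\]

\begin{proposition}\label{prop:semi}
For some $n\ge1$, the closure of $\cA$ generates a strongly continuous semigroup on $X$ with the following property. There are $\kappa\in(0,\frac14)$, $c>0$ and a finite-rank projection $\Pi$, commuting with the semigroup, such that for $s\ge0$
\[
\|e^{s\cA}(1-\Pi)\|\le Ce^{-(\kappa+c)s},\qquad\|e^{-s\cA}\Pi\|\le Ce^{(\kappa-c)s}.
\]
\end{proposition}
\begin{proof}
Let $x\in C_c^\infty$, and consider the integrand of order $j$ in $(\cA x,x)_X$, after integration by parts. The first two terms of each component contribute
\[
-\Big(\frac12+\frac{10j-11}{4\jb\xi^2}\Big)X_{1,j}^2-\Big(\frac12+\frac{10j-5}{4\jb\xi^2}\Big)X_{2,j}^2 .
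\]
By \eqref{symb} and Young's inequality, the other terms contribute at most
\[
b^{-1}\Big(-cX_{2,j+1}^2+C_0X_{1,j}^2+C_j\sum_{i<j}X_{1,i}^2+C_j\sum_{i\le j}X_{2,i}^2\Big),
\]
where $c$ and $C_0$ do not depend on $j$. Choose $n$ so that $C_0b^{-1}\le\frac18+\frac{10n-11}{4\jb\xi^2}$ on $\R$. All the remaining positive terms have coefficients that vanish at infinity. On a bounded interval they can be interpolated between $|x|^2$ and the negative terms $X_{1,n}^2$ and $X_{2,n+1}^2$. Hence, for some $\xi_0$,
\begin{equation}\label{diss}
(\cA x,x)_X\le-\tfrac14\|x\|_X^2+C\|x\|^2_{L^2(-\xi_0,\xi_0)}=-\tfrac14\|x\|_X^2+(\mathcal Kx,x)_X,
\end{equation}
where $\mathcal K$ is compact on $X$.

In the variable $\operatorname{arsinh}\xi$ and the unknowns $(b^{-3/2}x_1,x_2)$, the space $X$ is $H^n(\R)^2$, and the coefficients of $\cA$ are bounded with all their derivatives. The computation above shows that $\cA$ is bounded above on every $H^j$. Adding a small multiple of the second derivative gives a uniformly parabolic system, whose solutions obey $H^j$ bounds independent of that multiple. Letting it tend to zero, we obtain the semigroup.

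By \eqref{diss}, $\|e^{s(\cA-\mathcal K)}\|\le e^{-s/4}$. A compact perturbation of the generator does not change the essential growth bound \cite[Proposition IV.2.12]{EnNa}, so that of $e^{s\cA}$ is at most $-\frac14$. Then, by \cite[Theorem V.3.1]{EnNa}, for each $\kappa<\frac14$ the spectrum in $\{\operatorname{Re}\lambda\ge-\kappa\}$ consists of finitely many eigenvalues of finite algebraic multiplicity, and the growth bound on the complementary spectral subspace is less than $-\kappa$. Choose $\kappa\in(0,\frac14)$ so that no eigenvalue has real part $-\kappa$, and let $\Pi$ be the corresponding Riesz projection. It is real because $\cA$ is.
\end{proof}

\end{document}
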